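\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\BC}{\mathbb C}\newcommand{\BZ}{\mathbb Z}\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\St}{\mathrm{St}}
\newcommand{\Sh}{\mathrm{Sh}}\newcommand{\IC}{\mathrm{IC}}\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Ext}{\mathrm{Ext}}\newcommand{\ind}{\mathrm{ind}}
\newcommand{\CS}{\mathcal S}\newcommand{\CL}{\mathcal L}\newcommand{\CX}{\mathcal X}
\newcommand{\frm}{\mathfrak m}\newcommand{\frn}{\mathfrak n}\newcommand{\frp}{\mathfrak p}
\newcommand{\FP}{\mathfrak P}\newcommand{\FM}{\mathfrak M}\newcommand{\FN}{\mathfrak N}\newcommand{\FX}{\mathfrak X}
\newcommand{\pH}{{}^p\!H}
\newtheorem{thm}{Theorem}[section]\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
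\newtheorem{defn}[thm]{Definition}\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Ext-distinction of all irreducible representations for the linear and symplectic pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a $p$-adic field. We determine $\Ext^i_H(\pi,\chi)$ for every irreducible representation $\pi$ of $\GL_N(F)$ and every $i$ in three cases: $H=\GL_p\times\GL_q$ with $\chi$ unramified, the Shalika subgroup, and $H=\Sp_N$. The dimensions are multiplicities in the weight filtration of the direct image of the constant sheaf under an explicit map to a space of parameters. In degree zero this gives a criterion for an arbitrary irreducible representation to have a linear period or a Shalika model. For generic representations and $p=q$ the dimensions are binomial coefficients.
\end{abstract}

\maketitle

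\section{Introduction}

\subsection{Main results}
Fix a nonarchimedean local field $F$ of characteristic $0$, and write $G_N=\GL_N(F)$ and $\nu=|\det|$. Let $H$ be a closed subgroup of $G=G_N$ and $\chi$ a character of $H$. An irreducible representation $\pi$ of $G$ is $(H,\chi)$-distinguished if $\Hom_H(\pi,\chi)\ne0$. Prasad \cite{Pra} proposed to study all the groups $\Ext^i_H(\pi,\chi)$, taken in the category of smooth representations of $H$. Their alternating sum is the subject of a conjecture of Wan \cite{Wan}. That sum is additive in $\pi$, so it can be studied on induced representations. The individual groups are not additive. Yang \cite{Y23} computed them for discrete series, when $H=G_n\times G_n$ and when $H=\Sp_{2n}(F)$.

In this paper we compute them for all irreducible representations, in both cases. The answer is of Kazhdan--Lusztig type, and we first set up its notation.

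A \emph{letter} is an isomorphism class $a$ of irreducible cuspidal representations of some $G_d$. A self-dual letter is symplectic or orthogonal according to its Langlands parameter. Let $\beta$ be a cuspidal support, that is, a finite multiset of letters. Let $V=\bigoplus_aV_a$ be a graded vector space of dimension $\beta$ over an auxiliary finite field $\kappa$ of odd characteristic, and put
\[
G_V=\prod_a\GL(V_a),\qquad E_\beta=\bigoplus_a\Hom(V_a,V_{\nu a}).
\]
The orbits $O_\frm$ of $G_V$ on $E_\beta$ are indexed by the multisegments $\frm$ of support $\beta$. So are the irreducible representations with this support. We write them $\mathrm Z(\frm)$ in the Zelevinsky classification and $\mathrm L(\frm)$ in the Langlands classification \cite{Zel}. Fix $\Ql\cong\BC$. For an equivariant morphism $f:\CX\to E_\beta$ put
\begin{equation}\label{eq:w}
w_i(f,\frm)=\sum_j\big[\Gr^W_{j-i}\,\pH^j(f_!\Ql):\IC(O_\frm)\big].
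\end{equation}
Here $W$ is the weight filtration and multiplicities are taken over $\bar\kappa$. Since $f_!\Ql$ has weights $\le0$, the number $w_0$ counts $\IC(O_\frm)$ in the part of top weight.

\subsubsection{The linear case}
Let $H=G_p\times G_q$ with $k=q-p\ge0$. For $s\in\BC$ let
\[
\chi_s(g_1,g_2)=\nu(g_1)^{-s}\nu(g_2)^s .
\]
Up to twisting $\pi$, every unramified character of $H$ has this form. Put
\begin{equation}\label{eq:cb}
c=s-\tfrac{k-1}2,\qquad b=s+\tfrac{k-1}2,\qquad \Delta=\{\nu^c,\nu^{c+1},\dots,\nu^b\}.
\end{equation}
Thus $\Delta$ is a segment of $k$ characters of $G_1$, empty if $p=q$. We write $V_j$ for $V_{\nu^j}$.

A \emph{form} on a graded space $V'$ is a nondegenerate bilinear form pairing $V'_a$ only with $V'_{a^\vee}$. We require it to be symmetric if $a=\nu^j\rho$ with $j\in\frac12\BZ$ and $\rho$ symplectic, and skew-symmetric otherwise. This amounts to a symplectic form on the associated representation of the Weil group. Let $\CX$ be the variety of the following data:
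\begin{itemize}
\item a graded subspace $V'$ and vectors $e_j\in V_j$, for $\nu^j\in\Delta$, such that $V=V'\oplus\bigoplus_j\kappa e_j$;
\item a form on $V'$, and a self-adjoint $\xi'\in\bigoplus_a\Hom(V'_a,V'_{\nu a})$;
\item a vector $v\in V'_{b+1}$ and a linear form $v'$ on $V'_{c-1}$.
\end{itemize}
Define $f:\CX\to E_\beta$ by sending these data to the operator
\[
\xi|_{V'}=\xi'+v'(\cdot)e_c,\qquad e_c\mapsto e_{c+1}\mapsto\dots\mapsto e_b\mapsto v .
\]
For $k=0$ this is to be read as $\xi=\xi'+v'(\cdot)v$.

\begin{thm}\label{thm:lin}
For all $p\le q$, all $s\in\BC$, every irreducible representation $\mathrm Z(\frm)$ of $G_{p+q}$ and every $i\ge0$,
\[
\dim\Ext^i_{G_p\times G_q}(\mathrm Z(\frm),\chi_s)=w_i(f,\frm).
\]
In particular $\mathrm Z(\frm)$ is $(G_p\times G_q,\chi_s)$-distinguished if and only if $\IC(O_\frm)$ occurs in $\Gr^W_j\,\pH^j(f_!\Ql)$ for some $j$.
\end{thm}

For $p=q=n$ the theorem can be stated on the space of Langlands parameters, where it also covers Shalika models. The dual space $E_\beta^*=\bigoplus_a\Hom(V_{\nu a},V_a)$ is, up to transposition, the space of monodromy operators. Its orbits are again indexed by multisegments. Let $\mathcal Y_s$ be the variety of triples consisting of a form on $V$, a skew-adjoint $y\in E_\beta^*$, and a vector $v\in V_{s+1/2}$ with $yv=0$. Let $g_s:\mathcal Y_s\to E_\beta^*$ be the projection, and $g$ its restriction to the locus $v=0$. Let $\Sh\cong G_n\ltimes M_n(F)$ be the Shalika subgroup of $G_{2n}$, with its usual character $\psi$.

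\begin{thm}\label{thm:Lang}
For every irreducible representation $\mathrm L(\frn)$ of $G_{2n}$ and every $i\geq 0$,
\[
\dim\Ext^i_{G_n\times G_n}(\mathrm L(\frn),\chi_s)=w_i(g_s,\frn),\qquad
\dim\Ext^i_{\Sh}(\mathrm L(\frn),\psi)=w_i(g,\frn).
\]
\end{thm}

Here are two consequences in which no sheaves appear.

\begin{cor}\label{cor:gen}
Let $\pi$ be an irreducible generic representation of $G_{2n}$ with parameter $\phi=\bigoplus_\delta\delta^{\oplus m_\delta}$, where the $\delta$ are distinct and indecomposable. If $\phi$ is not symplectic, then $\Ext^i_{G_n\times G_n}(\pi,\chi_s)$ and $\Ext^i_{\Sh}(\pi,\psi)$ vanish for all $i$ and $s$. If $\phi$ is symplectic, both have dimension $\binom ri$, where
\[
r=\sum_{\delta\cong\delta^\vee}\lceil m_\delta/2\rceil+\sum_{\delta\not\cong\delta^\vee}m_\delta/2 .
\]
\end{cor}

For discrete series $r=1$. Dividing by the center removes one exterior generator, so this contains the vanishing theorem \cite[Theorem 1.1]{Y23}.

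\begin{cor}\label{cor:inv}
Suppose that the support of $\frm$ has no letter $\nu^{1/2}\rho$ with $\rho$ self-dual. Then $\Ext^i_{G_n\times G_n}(\mathrm Z(\frm),\BC)\cong\Ext^i_{G_n\times G_n}(\mathrm L(\frm),\BC)$ for all $i$.
\end{cor}

\subsubsection{The symplectic case}
Let $\CX^{\Sp}$ be the variety of graded decompositions $V=V^+\oplus V^-$ together with $\xi\in E_\beta$ such that $\xi V^-\subset V^+$ and $\xi:V^+\to V^-$ is bijective. Let $f^{\Sp}:\CX^{\Sp}\to E_\beta$ be the projection.

\begin{thm}\label{thm:Sp}
For every irreducible representation $\mathrm Z(\frm)$ of $G_{2n}$ and every $i\ge0$,
\[
\dim\Ext^i_{\Sp_{2n}(F)}(\mathrm Z(\frm),\BC)=w_i(f^{\Sp},\frm).
\]
\end{thm}

For instance, if $\beta=\rho+\nu\rho$ then $f^{\Sp}$ is the inclusion $\mathbb G_m\to\mathbb A^1$. The skyscraper at $0$ is the weight $0$ part of $\pH^1$, and it accounts for the group $\Ext^1(\St_2,\BC)=\BC$ found in \cite{Y23}.

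In degree zero, linear periods were previously classified for generic representations \cite{M14,M15} and for unitary representations \cite{Y22}, and for all irreducible representations when $p=1$ (see \cite{CH} and its references). Symplectic periods were studied in \cite{HR}, and classified for unitary and ladder representations in work of Offen--Sayag and Mitra--Offen--Sayag, see \cite{OS,MOS}. The shape of our varieties is suggested by relative Langlands duality \cite{BZSV}. The closest earlier result is due to Shtotland \cite{Sht}, who proves a relative Kazhdan--Lusztig isomorphism for the Iwahori-fixed vectors in $C_c^\infty(\Sp_{2n}\backslash\GL_{2n})$. We do not use it.

Our method is to identify the completion of $\ind_H^G\chi$ at $\beta$ with the equivariant Borel--Moore homology of a variety of flags over $\CX$, as a module over a quiver Hecke algebra. This handles all representations of finite length at once. We construct no map between the two modules. We show that they satisfy the same recursion under restriction, and that the recursion has only one solution. Comparing two modules in codimension one is a familiar device, see for example \cite{BF}. In the linear case it does not suffice, because the modules are not reflexive, and they need not be torsion-free until $s$ is deformed. The restriction of sheaves on self-dual quiver representations was studied, without the vectors $v,v'$, by Enomoto \cite{Eno}.

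Section \ref{sec:pre} collects what we need about quiver Hecke algebras and weights. Section \ref{sec:geo} connects them with representations of $G_N$. Section \ref{sec:Sp} treats the symplectic pair, where the argument is short, and Section \ref{sec:lin} treats the linear pair.

\section{Preliminaries}\label{sec:pre}

\subsection{Quiver Hecke algebras}
Let $R_\beta$ be the quiver Hecke algebra \cite{KL,Rou} of the quiver with arrows $a\to\nu a$. Put $r=|\beta|$. The algebra is generated by idempotents $e(w)$, one for each ordering (\emph{word}) $w$ of $\beta$, and by $x_1,\dots,x_r,\tau_1,\dots,\tau_{r-1}$. Two letters are \emph{adjacent} if they are joined by an arrow. We use the following relations.
\begin{itemize}
\item $\tau_je(w)=e(s_jw)\tau_j$.
\item $\tau_j^2e(w)$ is $0$, $\pm(x_j-x_{j+1})e(w)$ or $e(w)$, according as $w_j,w_{j+1}$ are equal, adjacent or neither.
\item $(\tau_jx_i-x_{s_j(i)}\tau_j)e(w)$ is $\pm e(w)$ if $w_j=w_{j+1}$ and $i\in\{j,j+1\}$, and is $0$ otherwise.
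\end{itemize}
The center consists of the polynomials symmetric in the variables of each letter, and $R_\beta$ is finite over it. The global dimension of $R_\beta$ is finite \cite{Kat}. We write $\hat R_\beta$ for the completion with respect to the grading, and $M_1\circ M_2$ for induction from $R_{\beta_1}\otimes R_{\beta_2}$. Induction is given by a bimodule that is free of finite rank on the right.

For a module $M$, let $e_aM$ (resp. $e_a^*M$) be the sum of the $e(w)M$ over the words beginning (resp. ending) with $a$. It is a module over $R_a\otimes R_{\beta-a}$, where $R_a=\BC[x]$ acts through $x_1$ (resp. $x_r$). We write $P(a',\pm x)$ for $\BC[[x]]$, with the generator of $R_a$ acting by $x$ and that of $R_{a'}$ by $\pm x$. A module indexed by a multiset with a negative multiplicity is zero.

\subsection{Lattices}
Let $S$ be a power series ring over $\BC$ and $S_0$ its ring of invariants under a finite reflection group. Then $S_0$ is again a power series ring. Let $K$ and $K_0$ be the fraction fields.

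A \emph{block} is a segment together with a linear form $u\in S$, its \emph{value}. Its \emph{symbols} are the pairs $(a,u)$ with $a$ in the segment. Consider a set of blocks of total support $\beta$ in which symbols of different blocks with the same value have neither equal nor adjacent letters. An \emph{arrangement} is an ordering of all the symbols which is increasing on each block. It determines a weight, namely a word and eigenvalues of the $x_j$. Let $M$ be an $S_0\otimes R_\beta$-module, finite over $S_0$. We say that $M$ \emph{has these blocks} if the generalized weights of $K\otimes M$ are the arrangements, each with multiplicity one.

\begin{lem}\label{lem:lat}
Suppose that $M$ has the given blocks.
\begin{enumerate}
\item The module $K_0\otimes M$ is absolutely simple and depends only on the blocks. In $K\otimes M$, the sum of the weight lines beginning (or ending) with a given symbol $(a,u)$ is zero or absolutely simple over $R_a\otimes R_{\beta-a}$.
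\item Let $\FP$ be a prime of height one in $S$ and $\frp=\FP\cap S_0$. Suppose that no two blocks with linked segments have values congruent modulo $\FP$. Then any two $R_\beta$-stable $S_{0,\frp}$-lattices in $K_0\otimes M$ are proportional.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that the symbols in places $j,j+1$ of an arrangement lie in different blocks. Then $\tau_j$, or $\tau_j(x_j-x_{j+1})\pm1$ if the letters are equal, maps its line isomorphically to the line of the transposed arrangement. Such transpositions connect any two arrangements. They also connect those with a given first or last symbol without moving that symbol. This proves simplicity.

Now list the blocks one after another. A $\tau_j$ internal to a block kills the corresponding line, since the transposed weight does not occur. Hence $K\otimes M$ is a quotient of the module induced from the one-dimensional modules of the blocks, and they are equal by dimension. The Noether--Deuring theorem gives the statement over $K_0$.

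Under the hypothesis of (2), the reduction of this induced module modulo $\FP$ is absolutely simple. Indeed, the operators above separate blocks with incongruent values, translating all $x_j$ by a constant is an automorphism, and a product of pairwise unlinked segments is simple \cite[Theorem 4.2]{Zel}. So every stable lattice has simple reduction, and (2) follows.
\end{proof}

\subsection{Modules from stacks}
Let $\FM_\beta=[E_\beta/G_V]$. Let $\FM_{\beta_1,\beta_2}$ be the stack of extensions with quotient of dimension $\beta_1$ and subobject of dimension $\beta_2$. Let $\tilde\FM_\beta\to\FM_\beta$ be the stack of complete flags of subrepresentations, with words read starting from the quotient. Let $\CL$ be the direct image of the constant sheaf under this map.

By Varagnolo--Vasserot and Rouquier \cite{VV}, the geometric Ext algebra $\Ext^*(\CL,\CL)$ is $R_\beta$. The $x_j$ are the first Chern classes of the steps of the flag, and the $\tau_j$ are classes of algebraic correspondences. So $R_\beta$ is even, and Frobenius acts in degree $2n$ by $|\kappa|^n$. Geometrically $\CL$ is a sum of shifts of the $\IC(O_\frm)$, all of which occur. Their multiplicity spaces $\Sigma_\frm$ are the simple $\hat R_\beta$-modules. For sheaves and weights on stacks see \cite{BBD,Sun}.

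For a complex $\mathcal K$ on $\FM_\beta$ put $Y(\mathcal K)=\Ext^*(\mathcal K,\CL)$. For $\iota:\FN\to\FM_\beta$ put $Y(\FN)=Y(\iota_!\Ql)$. This is the Borel--Moore homology of $\FN\times_{\FM_\beta}\tilde\FM_\beta$. The same notation applies to stacks over a product of several $\FM_\beta$ and copies of $B\mathbb G_m$. The following hold up to even shifts $[2n](n)$.
\begin{itemize}
\item[(Y1)] The restriction of $Y(\FN)$ to $R_{\beta_1}\otimes R_{\beta_2}$ is $Y(\FN\times_{\FM_\beta}\FM_{\beta_1,\beta_2})$, this stack being viewed over $\FM_{\beta_1}\times\FM_{\beta_2}$.
\item[(Y2)] If $\FN$ lies over $\FM_{\beta_1}\times\FM_{\beta_2}$, then $Y(\FN\times_{\FM_{\beta_1}\times\FM_{\beta_2}}\FM_{\beta_1,\beta_2})$ is the $R_\beta$-module induced from $Y(\FN)$.
\item[(Y3)] A closed substack and its complement give a long exact sequence. Moreover $Y$ is unchanged under a smooth map whose fibers are quotients of affine spaces by unipotent groups.
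\end{itemize}
(Y1) is adjunction and base change, and (Y3) is standard. For (Y2), there is a natural map for any complex $\mathcal K$ on $\FM_{\beta_1}\times\FM_{\beta_2}$, from the module induced from $Y(\mathcal K)$ to $Y$ of the convolution of $\mathcal K$. Both sides are cohomological functors, and the map is bijective for $\mathcal K=\CL\boxtimes\CL$. This object generates, since there are finitely many orbits and their stabilizers are connected.

\subsection{Weights}
Call $Y(\mathcal K)$ \emph{pure} if it is even and $|\kappa|^n$ is the only Frobenius eigenvalue in degree $2n$. Call it \emph{split} if moreover Frobenius acts by these scalars.

\begin{lem}\label{lem:split}
Suppose that $Y(\FN)$ is pure, and that its completion is torsion-free and has blocks for a ring $S_0$ which is a quotient of the center. Then $Y(\FN)$ is split.
\end{lem}

\begin{proof}
Frobenius, divided by $|\kappa|^n$ in degree $2n$, is a module automorphism which is unipotent in each degree. By Lemma \ref{lem:lat}(1) it is multiplication by an element of $S_0$, which has degree $0$. So it is the identity.
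\end{proof}

\begin{prop}\label{prop:wt}
Let $f:\CX\to E_\beta$ be equivariant and suppose that $Y=Y([\CX/G_V])$ is split. Then $\dim\Ext^i_{R_\beta}(Y,\Sigma_\frm)=w_i(f,\frm)$.
\end{prop}

\begin{proof}
Put $\mathcal K_0=f_!\Ql$. Suppose that $\mathcal K_i$ has been defined and $Y(\mathcal K_i)$ is split. Its graded projective cover is $Y(\mathcal P_i)$, where $\mathcal P_i$ is a direct summand of a sum of complexes $\CL[2n](n)$. So $\mathcal P_i$ is pure of weight $0$. The covering map comes from a Frobenius-invariant geometric morphism $\mathcal K_i\to\mathcal P_i$, which lifts to $\kappa$ \cite[5.1.2]{BBD}. Let $\mathcal K_{i+1}$ be its cone. Then $Y(\mathcal K_{i+1})$ is the kernel of the covering map, and is split.

The process stops because $R_\beta$ has finite global dimension and $\CL$ generates. Thus $Y(\mathcal P_\bullet)$ is the minimal projective resolution of $Y$. Hence $\dim\Ext^i(Y,\Sigma_\frm)$ is the number of summands of $\mathcal P_i$ that are shifts of $\IC(O_\frm)$.

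The complex $\mathcal K_0$ is an iterated extension of the $\mathcal P_i[-i]$. This gives a spectral sequence
\[
E_1^{i,n}=\pH^n(\mathcal P_i)\Longrightarrow\pH^{i+n}(\mathcal K_0),
\]
with $E_1^{i,n}$ pure of weight $n$. The differential $d_1$ vanishes by minimality, since otherwise $\mathcal P_i\to\mathcal P_{i+1}$ would have an invertible component between simple summands. The higher differentials change the weight, so they vanish. Therefore $\Gr^W_n\pH^{i+n}(\mathcal K_0)=\pH^n(\mathcal P_i)$.
\end{proof}

\section{The geometric lemma}\label{sec:geo}

Call a smooth representation \emph{locally finitely generated} if each of its Bernstein components is finitely generated. The Bernstein components of $G_N$ are module categories over tensor products of affine Hecke algebras of type A, compatibly with Jacquet functors \cite{BK,Hei,Roc}. Their completions at a central character are described by quiver Hecke algebras \cite{Lus,BrK,Rou}. We use these results in the following form.

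\begin{thm}\label{thm:Phi}
Completion at $\beta$ gives an exact functor $\Phi_\beta$ from locally finitely generated representations of $G_N$ to finitely generated $\hat R_\beta$-modules, and likewise for Levi subgroups. It restricts to an equivalence between finite length representations with support $\beta$ and finite length modules. Moreover:
\begin{enumerate}
\item $\Phi$ commutes with exterior products, and takes normalized Jacquet functors to restriction. So it takes their left adjoints $\sigma_1\boxtimes\sigma_2\mapsto\sigma_2\times\sigma_1$ to induction.
\item For a single letter $a$, the variable $x$ is the parameter of the deformation $\nu^xa$.
\item $\Phi_\beta(\mathrm Z(\frm))=\Sigma_\frm$.
\item $\Ext^i_G(\mathcal V,\pi)=\Ext^i_{\hat R_\beta}(\Phi_\beta\mathcal V,\Phi_\beta\pi)$ for $\pi$ of finite length with support $\beta$.
\end{enumerate}
\end{thm}

In (3), both sides are the head of the same ordered product of segment modules \cite{Zel,Kat}. Part (4) is flatness of completion. The same applies to representations over $\BC[T^{\pm1}]$, completed also at $T=1$.

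For the pairs $(H,\chi)$ in this paper, a conjugate of $g\mapsto{}^tg^{-1}$ preserves $H$ and inverts $\chi$. By the theorem of Gelfand and Kazhdan it takes an irreducible $\pi$ to $\pi^\vee$. With Frobenius reciprocity this gives
\begin{equation}\label{eq:Frob}
\Ext^i_H(\pi,\chi)=\Ext^i_H(\pi^\vee,\chi^{-1})=\Ext^i_G(\ind_H^G\chi,\pi).
\end{equation}
Here $\ind$ is unnormalized compact induction.

Let $P=M_PU$ be the stabilizer of a $d$-dimensional subspace $X\subset F^N$, so that $M_P=\GL(X)\times\GL(F^N/X)$. By the geometric lemma \cite[Theorem 5.2]{BZ}, the normalized Jacquet module of $\ind_H^G\chi$ along $P$ is filtered by the $H$-orbits of such subspaces. Open orbits give subobjects. The orbit of $X$ contributes
\begin{equation}\label{eq:orbit}
\ind_{\overline{P\cap H}}^{M_P}\big(\chi\,\delta_P^{1/2}\,\delta_{U\cap H}^{-1}\big).
\end{equation}
The bar denotes the image in $M_P$, and $\delta_{U\cap H}$ is the modulus of conjugation on $U\cap H$. To compute $e_a$ we need only the part that is cuspidal for $\GL(X)$. That part vanishes if $\overline{P\cap H}$ contains the unipotent radical of a proper parabolic subgroup of $\GL(X)$. We then call the orbit \emph{irrelevant}.

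The remaining input concerns discrete series.

\begin{thm}\label{thm:known}
\begin{enumerate}
\item A cuspidal representation of $G_{2r}$ has no nonzero $\Sp_{2r}(F)$-invariant linear form \cite{HR}.
\item If $r\ne r'$ and $r+r'>1$, a cuspidal representation of $G_{r+r'}$ has no nonzero $G_r\times G_{r'}$-invariant linear form \cite[Theorem 3.1]{M14}.
\item For a discrete series representation $\delta$ of $G_{2r}$, the space $\Hom_{G_r\times G_r}(\delta,\BC)$ has dimension $1$ if the parameter of $\delta$ is symplectic, and $0$ otherwise \cite{JR,M14,KR,Hen}.
\end{enumerate}
\end{thm}

\section{The symplectic pair}\label{sec:Sp}

A \emph{symplectic system} is a family of finitely generated $\hat R_\beta$-modules $M(\beta)$ with $M(0)=\BC$ such that, for all $a$ and $\beta$,
\begin{equation}\label{eq:Sp}
\begin{aligned}
e_aM(\beta)&\cong P(\nu a,x)\circ M(\beta-a-\nu a),\\
e_a^*M(\beta)&\cong M(\beta-a-\nu^{-1}a)\circ P(\nu^{-1}a,x).
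\end{aligned}
\end{equation}

\subsection{The orbit analysis}
Let $\CS_N=\ind_{\Sp_N(F)}^{G_N}\BC$ for $N$ even, and $\CS_N=0$ for $N$ odd.

\begin{prop}\label{prop:Sp-p}
The $\CS_N$ are locally finitely generated, and the $\Phi_\beta(\CS_N)$ form a symplectic system.
\end{prop}

\begin{proof}
If the radical of $X$ is neither $0$ nor $X$, the orbit is irrelevant. If $X$ is nondegenerate, the cuspidal part vanishes by Theorem \ref{thm:known}(1).

Let $X$ be isotropic. Then $\overline{P\cap H}$ acts by some $g$ on $X$, by a symplectic map on $X^\perp/X$, and by ${}^tg^{-1}$ on $F^N/X^\perp$. It contains the unipotent radical of the stabilizer of $X^\perp/X$ in $\GL(F^N/X)$. We have $\delta_P^{1/2}=\nu(g)^{N/2}$ and $\delta_{U\cap H}=\nu(g)^{d+1}$. The square root of the modulus of that stabilizer is $\nu(g)^{N/2-d}$. So \eqref{eq:orbit} is obtained from
\[
\CS_{N-2d}\boxtimes\ind_{\{(g,{}^tg^{-1})\}}^{G_d\times G_d}\nu(g)^{-1}
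\]
by normalized induction from $G_{N-2d}\times G_d$ to $G_{N-d}$. The second factor is a twist of the regular representation. Its completion at $(a,a')$ is $P(\nu a,x)$ if $a'=\nu a$, and $0$ otherwise.

Finite generation follows by induction, because it can be tested on a parabolic subalgebra of an affine Hecke algebra. We also obtain the first isomorphism in \eqref{eq:Sp}. Applying $g\mapsto{}^tg^{-1}$ to this Jacquet module gives the second.
\end{proof}

\subsection{The dual side}
Put $\FN(\beta)=[\CX^{\Sp}/G_V]$. This is the stack of graded spaces $W=V^+$ with maps $\xi^2:W_a\to W_{\nu^2a}$. The associated point of $\FM_\beta$ is $W\oplus\xi W$.

\begin{prop}\label{prop:Sp-g}
The modules $Y(\FN(\beta))$ are pure, and their completions form a symplectic system.
\end{prop}

\begin{proof}
Let $L$ be a line placed at $a$. A surjection $W\oplus\xi W\to L$ of representations is the same as a surjection $W\to L$ killing $\xi^2W$. Let $W'$ be the kernel of the latter. The kernel of the former is an extension of $L$, placed at $\nu a$, by $W'\oplus\xi W'$.

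After tensoring with $L^{-1}$, extensions of $L$ by $W'$ are classified by the complex $[W'_a\to W'_{\nu^2a}]$. Extensions of $L$ at $\nu a$ by $W'\oplus\xi W'$ are classified by
\[
[\xi W'_a\oplus W'_{\nu a}\to W'_{\nu^2a}\oplus\xi W'_{\nu a}].
\]
This is the sum of the first complex and an acyclic one. So the two stacks of extensions are isomorphic. Now (Y1) and (Y2) give the first isomorphism in \eqref{eq:Sp}, and purity follows by induction. The second isomorphism follows in the same way after passing to dual spaces.
\end{proof}

\subsection{Uniqueness}
\begin{prop}\label{prop:Sp-u}
The members of a symplectic system are unique up to isomorphism. The nonzero ones are torsion-free and have blocks, over a quotient $S_0$ of the center.
\end{prop}

\begin{proof}
We use induction on $|\beta|$. We have $M=M(\beta)=0$ unless $\beta=\sum_{i=1}^n(a_i+\nu a_i)$. Take $S=\BC[[z_1,\dots,z_n]]$, the blocks $(\{a_i,\nu a_i\},z_i)$, and the group of permutations preserving the $a_i$. Specializing the variables of each letter to the values of its symbols maps the center onto $S_0$.

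For $a=a_i$, let $S_a$ be the ring of invariants of the stabilizer of $z_i$. It is the image of the center of $\hat R_a\hat\otimes\hat R_{\beta-a}$. As an $S_a$-module, $e_aM$ is a sum of copies of $\BC[[z_i]]\hat\otimes M(\beta-a-\nu a)$. Hence $M$ is torsion-free over $S_0$. It has the stated blocks, because the weights of an induced module are the shuffles of the weights of the factors.

Let $M'$ be the member of a second system. By Lemma \ref{lem:lat}(1) we may view $M$ and $M'$ as lattices in one $K_0$-space. An isomorphism $e_aM\cong e_aM'$ is then multiplication by an element of the fraction field of $S_a$. Together these elements form an operator $\gamma$ with $M'=\gamma M$. It acts by a scalar $\gamma_i\in K$ on the arrangements beginning in block $i$. In the same way $M'=\gamma^*M$, with scalars $\gamma_j^*$ depending on the last block.

Since $\gamma^{-1}\gamma^*$ preserves $M$, its eigenvalues are units of $S$. All pairs $(i,j)$ occur as the first and last block of an arrangement. So the $\gamma_i$ have a common divisor, which is invariant under the reflection group. At a ramified prime $(z_i-z_j)$, where $a_i=a_j$, the two lattices are proportional over $K_0$ by Lemma \ref{lem:lat}(2). Hence the divisor comes from the factorial ring $S_0$. After rescaling $M'$, the operator $\gamma$ acts on each $e_aM$ by a unit of $S_a$, and $M'=M$.
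\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Sp}]
By Propositions \ref{prop:Sp-p}--\ref{prop:Sp-u}, $\Phi_\beta(\CS_N)$ is the completion of $Y(\FN(\beta))$. The latter is split by Lemma \ref{lem:split}. Apply \eqref{eq:Frob}, Theorem \ref{thm:Phi} and Proposition \ref{prop:wt}.
\end{proof}

\section{The linear pair}\label{sec:lin}

We let $k=q-p$ be any integer, define $c$ and $b$ by \eqref{eq:cb}, and deform $s$ to $s+t$ with a formal variable $t$. Exchanging the two factors of $H$ replaces $(k,s,t)$ by $(-k,-s,-t)$. All statements below are invariant under this symmetry.

The \emph{left data} of $(k,s)$ are the following triples $\omega=(a,u,(k',s'))$:
\[
(\nu^c,\,t,\,(k-1,s+\tfrac12)),\qquad(\nu^{1-c},\,-t,\,(k+1,s-\tfrac12)),\qquad(a,\,0,\,(k,s))\ \text{ for $a$ symplectic}.
\]
The \emph{right data} are
\[
(\nu^b,\,t,\,(k-1,s-\tfrac12)),\qquad(\nu^{-1-b},\,-t,\,(k+1,s+\tfrac12)),\qquad(a,\,0,\,(k,s))\ \text{ for $a$ symplectic}.
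\]
We call $(\beta;k,s)$ \emph{exceptional} if $k=0$ and $\beta=\nu^{-1/2}\rho+\nu^{1/2}\rho$ with $\rho$ self-dual. There are then two words, $w_+=(\nu^{1/2}\rho,\nu^{-1/2}\rho)$ and its reverse $w_-$.

\begin{defn}
A \emph{linear system} is a family of finitely generated $\hat R_\beta[[t]]$-modules $M(\beta;k,s)$, with $M(0;0,s)=\BC[[t]]$ and $M(0;k,s)=0$ for $k\ne0$, such that $M=M(\beta;k,s)$ satisfies the following.
\begin{itemize}
\item[(L)] For each letter $a$ there is an exact sequence
\[
0\to M(\beta-a-a^\vee;k,s)\circ P(a^\vee,-x)\to e_aM\to\bigoplus_\omega M(\beta-a;k',s')\to0 .
\]
The sum is over the left data with letter $a$, and $x$ acts on the summand for $\omega$ by $u$.
\item[(R)] The same holds for $e_a^*M$, with submodule $P(a^\vee,-x)\circ M(\beta-a-a^\vee;k,s)$ and the right data.
\item[(S)] In the exceptional case, $\tau_1:e(w_\pm)M\to e(w_\mp)M$ has finite-dimensional cokernel. Here we take the upper signs if $\rho$ is orthogonal and the lower signs if $\rho$ is symplectic.
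\end{itemize}
\end{defn}

\subsection{The orbit analysis}
Let $\CS_{p,q}(s)$ be the compact induction from $G_p\times G_q$ of the character $\chi_s\cdot T^{\operatorname{val}\det g_2-\operatorname{val}\det g_1}$, with values in $\BC[T^{\pm1}]$. Near $T=1$ this character is $\chi_{s+t}$. Put $M(\beta;q-p,s)=\Phi_\beta(\CS_{p,q}(s))$, and let it be zero if no $p,q\ge0$ fit the degree of $\beta$.

\begin{prop}\label{prop:lin-p}
The $\CS_{p,q}(s)$ are locally finitely generated over $\BC[T^{\pm1}]$, and these modules form a linear system.
\end{prop}

\begin{proof}
First let $a$ be a letter of degree $r+r'>1$. Let $H_0\subset G_r\times G_{r'}$ be the subgroup on which both determinants are units. The restriction of $a$ to $G_r\times G_{r'}$ is projective modulo the center. So its $H_0$-coinvariants form a projective module on the smooth curve of unramified characters of $G_r\times G_{r'}$ that agree with $a$ on the center. This module is free on each component of the curve, and each component contains the restriction of a power of $\nu$. By Theorem \ref{thm:known}, $\Phi_a(\CS_{r,r'}(s))$ is therefore $\BC[[t]]$, with $x=0$, if $r=r'$ and $a$ is symplectic. It is zero otherwise. In degree one, $\CS_{0,1}(s)$ and $\CS_{1,0}(s)$ are the characters $\nu^{s+t}$ and $\nu^{-s-t}$.

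Now let $H$ be the centralizer of the involution $\varepsilon$ of $F^N$. If $X\cap\varepsilon X$ is neither $0$ nor $X$, the orbit is irrelevant.

Suppose that $X\cap\varepsilon X=0$. This orbit is open, and $U\cap H=1$. The group $\overline{P\cap H}$ acts by the same element $g$ on $X$ and on $X'=(X+\varepsilon X)/X$. It acts by an element $h\in G_{p-d}\times G_{q-d}$ on $F^N/(X+\varepsilon X)$, and contains the unipotent radical of the stabilizer of $X'$. The character $\delta_P^{1/2}=\nu(g)^{(N-2d)/2}\nu(h)^{-d/2}$ is the square root of the modulus of that stabilizer. So \eqref{eq:orbit} is $C_c^\infty(G_d)\times\CS_{p-d,q-d}(s)$, where $C_c^\infty(G_d)$ is the regular representation of $G_d\times G_d$. This gives the submodule in (L).

Suppose that $X=\varepsilon X$, with eigenspaces of dimensions $(r,r')$. These orbits are closed. We have $\overline{P\cap H}=(G_r\times G_{r'})\times(G_{p-r}\times G_{q-r'})$, and $\delta_P^{1/2}\delta_{U\cap H}^{-1}=\chi_{-(k+r-r')/2}\boxtimes\chi_{(r'-r)/2}$. So \eqref{eq:orbit} is
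\[
\CS_{r,r'}\big(s-\tfrac{k+r-r'}2\big)\otimes_{\BC[T^{\pm1}]}\CS_{p-r,q-r'}\big(s+\tfrac{r'-r}2\big).
\]
By the first paragraph, the cases $(r,r')=(0,1)$, $(1,0)$ and $r=r'$ give the three kinds of left data, and no others contribute. This proves (L), and finite generation follows by induction. Applying $g\mapsto{}^tg^{-1}$ gives (R).

It remains to prove (S). If $\rho$ is a character, it is orthogonal. The cokernel in (S) is the largest quotient of $M$ in which $w_+$ does not occur, so it is a completion of the $\SL_2(F)$-coinvariants of $\CS_{1,1}(s)$. These are finite-dimensional, because $H\cdot\SL_2(F)=G_2$ and the inducing character involves $T$ on $H\cap\SL_2(F)$.

If $\rho$ has degree $d>1$, then (L) shows that $e(w_\pm)M\cong\BC[[x,t]]$, with $\tau_1^2=\pm2x$. So exactly one of the two maps $\tau_1$ is bijective. Hence for each $s$ exactly one of $\St_2(\rho)$ and $\mathrm Z(\{\nu^{-1/2}\rho,\nu^{1/2}\rho\})$ is $\chi_s$-distinguished, and it is $\St_2(\rho)$ exactly when $e(w_+)M\to e(w_-)M$ is bijective. By finite generation, each of the two is distinguished for a closed set of $s$. So the alternative is independent of $s$. For $s=0$, Theorem \ref{thm:known}(3) says that $\St_2(\rho)$ is distinguished if and only if $\rho$ is orthogonal.
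\end{proof}

\subsection{The dual side}
For $k\ge0$ let $\FN(\beta;k,s)$ be the stack of the following data: a graded space $V'$ of dimension $\beta-\Delta$ with a form, a self-adjoint $\xi'$, a line $\Lambda$, and maps
\[
v:\Lambda\to V'_{b+1},\qquad v':V'_{c-1}\to\Lambda .
\]
It maps to $\FM_\beta\times B\mathbb G_m$. The space $V$ is the sum of $V'$ and one copy of $\Lambda$ at each letter of $\Delta$, and $\xi$ is defined as in the introduction. We let $t$ act by $c_1(\Lambda)$. Trivializing $\Lambda$ gives the stack $[\CX/G_V]$.

For $k<0$ we define $\FN$ by the symmetry, inverting $\Lambda$. For $k=0$ the two definitions agree. Indeed, if $(vv')^*$ denotes the adjoint, then
\begin{equation}\label{eq:sym}
\xi'+vv'=\big(\xi'+vv'+(vv')^*\big)-(v')^*v^*,
\end{equation}
and the right side describes a point of $\FN(\beta;0,-s)$ with line $\Lambda^{-1}$.

\begin{prop}\label{prop:lin-g}
The modules $Y(\FN(\beta;k,s))$ are pure, and their completions form a linear system.
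\end{prop}

\begin{proof}
We may assume $k\ge0$. By (Y1), $e_aY(\FN)=Y(\FX)$. Here $\FX$ classifies a point of $\FN$ with a surjection $\mu:V\to L$ onto a line at $a$ such that $\mu\xi=0$. It is viewed over $\FM_a\times\FM_{\beta-a}$ by $(L,\ker\mu)$.

Let $\mu'$ be the restriction of $\mu$ to $V'$, and let $w:L^{-1}\to V'_{a^\vee}$ represent $\mu'$ with respect to the form. If $a\in\Delta$, let $\mu_0:\Lambda\to L$ be the other component of $\mu$. The equation $\mu\xi=0$ forces $\mu_0=0$ unless $a=\nu^c$. To each left datum with letter $a$ we attach a section of a line bundle on $\FX$:
\[
\sigma_1=\begin{cases}\mu_0&k>0\\ \mu'v&k=0\end{cases}\ \ (a=\nu^c),\qquad
\sigma_2=v'w\ \ (a=\nu^{1-c}),\qquad
\sigma_3=\langle w,w\rangle\ \ (a\text{ symplectic}).
\]
For $a=\nu^c$ we have $\mu'\xi'+\sigma_1v'=0$. If also $a=\nu^{1-c}$, evaluate this on $w$. The form is skew-symmetric on characters, so $\langle w,\xi'w\rangle=0$, and we get $\sigma_1\sigma_2=0$. Thus the open loci $\sigma_j\ne0$ are disjoint. We identify each of them, compatibly with $\ker\mu$.

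\emph{The locus $\sigma_2\ne0$.} Here $\mu_0=0$, $\xi'w=0$, and $\sigma_2$ identifies $L^{-1}$ with $\Lambda$. So $x=-t$. The vectors representing $\mu'$ and $v'$ span a hyperbolic plane, whose orthogonal complement we call $V''$. Then $\ker\mu$ is the sum of $V''$, the line $w$ at $\nu^{c-1}$, and the copies of $\Lambda$. The operator $\xi$ carries $w$ to the first of these copies, or to $v$ if $k=0$. The operator $\xi'$ consists of a self-adjoint operator on $V''$, an arbitrary map from $V''_{c-2}$ to the line $w$, and the adjoint of this map. So the locus is $\FN(\beta-a;k+1,s-\frac12)$.

\emph{The locus $\sigma_1\ne0$.} If $k=0$, apply the previous case and \eqref{eq:sym}. If $k>0$, then $\mu_0$ identifies $L$ with $\Lambda$, so $x=t$. The equation $\mu\xi=0$ only determines $v'=-\mu'\xi'$. Projection identifies the kernel of $\mu$ in $V_c$ with $V'_c$, and $-\mu'$ becomes the new $v'$. So the locus is $\FN(\beta-a;k-1,s+\frac12)$.

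\emph{The locus $\sigma_3\ne0$.} The line $w$ splits off orthogonally and is killed by $\xi'$. The locus is $\FN(\beta-a;k,s)\times B(\BZ/2)$, and $x=0$.

\emph{The closed complement $\FX_0$.} Here $\mu_0$, $\mu'v$, $\xi'w$, $v'w$ and $\langle w,w\rangle$ all vanish. Hence $V''=w^\perp/w$ defines a point of $\FN''=\FN(\beta-a-a^\vee;k,s)$. Let $Q$ be its image in $\FM_{\beta-a-a^\vee}$. Then $\ker\mu$ is an extension of $Q$ by the line $L^{-1}$ at $a^\vee$. We obtain a map from $\FX_0$ to the stack $\mathfrak E$ of such extensions, over the base $\FN''\times B\mathbb G_m$.

Fix a point of the base and write $V'=L^{-1}\oplus V''\oplus L$. The fiber of $\FX_0$ is the quotient by a unipotent group of the vector space of the remaining components of $\xi',v,v'$. These are:
\begin{itemize}
\item an arbitrary $\eta:V''_{\nu^{-1}a^\vee}\to L^{-1}$, together with its adjoint;
\item an arbitrary $v_0:\Lambda\to L^{-1}$, if $a^\vee=\nu^{b+1}$;
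\item possibly maps $L\to L^{-1}$ and $L\to\Lambda$.
\end{itemize}
The fiber of $\mathfrak E$ is $[\Hom(Q_{\nu^{-1}a^\vee},L^{-1})/\Hom(Q_{a^\vee},L^{-1})]$. If both of these letters lie in $\Delta$, the two copies of $\Lambda$ cancel. After this cancellation, the map on fibers is given by a homomorphism of unipotent groups and a surjective linear map. That linear map is $(\eta,v_0)$ if $k>0$, and $\eta+v_0v'$ if $k=0$. By (Y3) and (Y2), the completion of $Y(\FX_0)$ is the submodule in (L).

By induction all these pieces are pure, hence even. So the long exact sequence in (Y3) breaks into short exact sequences. This proves (L) and purity. Passing to dual spaces identifies $\FN(\beta;k,s)$ with $\FN(\beta^\vee;k,-s)$ and exchanges subobjects with quotients, which gives (R).

In the exceptional case, $e(w_-)Y$ is the homology of $\FN$ and $e(w_+)Y$ is the homology of the locus $\xi=0$. The two maps $\tau_1$ are the direct image and the Gysin map. If $\rho$ is symplectic, then $\xi=\xi'$ is a free coordinate, and the Gysin map is bijective. If $\rho$ is orthogonal, then $\xi'=0$ and $\xi=vv'$. Either $\xi$ vanishes identically, and the direct image is bijective, or $(v,v')$ ranges over a plane. In the latter case the image is the ideal $(x-t,x+t)$ generated by the classes of the two axes. This proves (S).
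\end{proof}

\subsection{Uniqueness}
\begin{prop}\label{prop:lin-u}
The members of a linear system are unique up to isomorphism. The nonzero ones are torsion-free and have blocks, over a quotient $S_0$ of the center of $\hat R_\beta[[t]]$ in which $t\neq 0$.
\end{prop}

\begin{proof}
We use induction on $|\beta|$ and assume $k\ge0$. Let $M=M(\beta;k,s)$, and let $M'$ be the member of a second system. Everything said about (L) applies also to (R).

\smallskip
\emph{Step 1: the blocks.} By (L), $M=0$ unless
\[
\beta=\Delta+J+\sum_{i=1}^n(a_i+a_i^\vee),
\]
where $J$ is a set of distinct symplectic letters. Let $S=\BC[[z_1,\dots,z_n,t]]$. The blocks are $(\Delta,t)$ if $k>0$, the $(a,0)$ for $a\in J$, and the \emph{moving} symbols $(a_i,z_i)$ and $(a_i^\vee,-z_i)$. We call the last two \emph{partners}. Let $S_0$ be the ring of invariants of the signed permutations of the $z_i$ that preserve the set of blocks. Specializing variables to values maps the center onto $S_0$.

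Write (L) as $0\to A\to e_aM\to\bigoplus B_\omega\to0$, omitting the zero summands, and put $y_\omega=x-u$. We have $A=0$ unless $a$ is the letter of a moving symbol $(a,z)$. In that case let $S_a$ be the ring of invariants of its stabilizer. As an $S_a$-module, $A$ is a sum of copies of $\BC[[z]]\hat\otimes M(\beta-a-a^\vee;k,s)$. So $A$ is torsion-free over $S_a$, and $A/y_\omega A$ is torsion-free over $S_a/y_\omega$.

A datum $\omega$ with $B_\omega\ne0$ is of one of two kinds.
\begin{itemize}
\item It is \emph{regular} if $(a,u)$ is the first symbol of $\Delta$ or a symbol of $J$. The symbols of $B_\omega$ are obtained by deleting this one, and $B_\omega$ is torsion-free over $S_0$.
\item It is \emph{degenerate} in the other cases: $(\nu^{1-c},-t)$, or $(\nu^c,t)$ with $k=0$, or $(a,0)$ with $a\notin J$. The symbols of $B_\omega$ are obtained by specializing a moving symbol to $(a,u)$ and deleting it. Its partner becomes the first symbol of the new $\Delta$, or a symbol of the new $J$. Here $B_\omega$ is torsion-free and has blocks over $S_a/y_\omega$.
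\end{itemize}
A central element with image $0$ in $S_0$ kills $A$ and the $B_\omega$. It therefore defines maps $B_\omega\to A$, and these vanish because $y_\omega$ is injective on $A$. So $M$ is an $S_0$-module. In $K\otimes e_aM$, the module $A$ contributes the arrangements beginning with a moving symbol, and the regular $B_\omega$ contribute the others. Thus $M$ has the stated blocks.

\smallskip
\emph{Step 2: the exceptional case.} Here $S_0=\BC[[z,t]]$, and for each word $A$ is free of rank one. Since $\nu^c\cdot\nu^{1-c}=\nu$, there are three possibilities. Either there is no left datum on either word, or there is one and it is on $w_-$, or there are two and both are on $w_+$. In the last two cases $\rho$ is a character, hence orthogonal.

One word space is thus free of rank one. The torsion of the other is killed by $\tau_1$, hence by $z$. It also embeds in $\bigoplus S_0/(z\mp t)$, so it is zero. This second word space is therefore isomorphic to an ideal $\mathfrak a$ of finite colength. The two maps $\tau_1$ are multiplications by elements of $S_0$ whose product is $z$ times a unit, and (S) tells which of them is a unit.

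In the first two cases $\mathfrak a=S_0$, and $M$ is determined. In the third case $z\in\mathfrak a$, so $\mathfrak a=(z,t^j)$. Also $A=(z^2-t^2)$, so $j\le2$. The quotient $\mathfrak a/A$ is not cyclic, which excludes $j=0$ and $j=2$. So $\mathfrak a=(z,t)$, and $M$ is again determined. From now on $(\beta;k,s)$ is not exceptional.

\smallskip
\emph{Step 3: a vanishing principle.} We claim that no finitely generated $\hat R_\beta[[t]]$-module $D$ has both of the following properties.
\begin{itemize}
\item[(i)] For every letter $a$, the product of the $y_\omega$ over the degenerate left data with letter $a$ kills $e_aD$. In particular $e_aD=0$ if there are none. The same holds on the right.
\item[(ii)] For some degenerate left datum $\omega$, with letter $a$, we have $e(a,w)D\ne0$ for every word $w$ of $B_\omega$.
\end{itemize}

First note that if $a'$ is the letter of exactly one degenerate left datum, then no word of $D$ begins with $(a',a')$. For on such a word space $x_1$ acts by $u$, so $(u-x_2)\tau_1=\pm1$, and Nakayama's lemma applies. The same holds on the right.

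Since $B_\omega$ has a word beginning with $a^\vee$, the module $D$ has a word beginning with $(a,a^\vee)$. So $a$ is not symplectic. Using the symmetry if $k=0$, we may assume $a=\nu^{1-c}$. If $a^\vee=a$, then $\nu^c=\nu a\ne a$, and the previous paragraph gives a contradiction. If $a$ and $a^\vee$ are distinct and not adjacent, then $\tau_1$ is invertible on this word, and $e_{a^\vee}D\ne0$. This contradicts (i), since $a^\vee=\nu^{c-1}$ is neither $\nu^c$ nor $\nu^{1-c}$. So $a^\vee=\eta\nu^\epsilon$ with $\eta^2=1$ and $\epsilon=\pm\frac12$.

The module $B_\omega$ has a word ending with $\nu^b=\nu^ka^\vee$. By (i), this is the letter of a degenerate right datum. So either $k=0$ or $\nu^b=\nu^{-1-b}$. The latter gives $2\epsilon+2k+1=0$, so $k=0$ in both cases. The letters of the degenerate right data are then among $a^\vee$, $\nu^{-1}a$, and the symplectic letters outside $J$.

Every symbol of $B_\omega$ can now be placed last. Hence $J$ is empty. A symplectic moving pair of $B_\omega$ would give a word ending with $(a',a')$, which was excluded. Any other moving pair would have both letters in $\{a^\vee,\nu^{-1}a\}$. This is impossible, since these two characters are neither self-dual nor dual to each other. So $\beta=a+a^\vee$ is exceptional, a contradiction. The claim is proved.

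\smallskip
\emph{Step 4: $M$ is torsion-free.} Let $D$ be the $S_0$-torsion submodule. Then $e_aD$ embeds in the sum of the degenerate $B_\omega$, so (i) holds. If $D\ne0$, some $e_aD$ projects onto a nonzero submodule of some $B_\omega$. By Lemma \ref{lem:lat}(1) this submodule has full rank, so (ii) holds. Hence $D=0$. By Lemma \ref{lem:lat}(1) we may now view $M$ and $M'$ as lattices in one $K_0$-space.

\smallskip
\emph{Step 5: codimension one.} We show that $M_\frp$ and $M'_\frp$ are proportional for each prime $\frp$ of height one in $S_0$. Let $\FP$ be a prime of $S$ above $\frp$. By Lemma \ref{lem:lat}(2) we may assume that two linked blocks have congruent values modulo $\FP$. There are three possibilities.
\begin{itemize}
\item[(a)] $\FP=(z_i\pm z_j)$, and two moving symbols with adjacent letters meet, as do their partners.
\item[(b)] $\FP=(z_i)$, and $a_i$ is adjacent to $a_i^\vee$ or to a letter of $J$. In particular $a_i$ is not self-dual.
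\item[(c)] $\FP=(z_i\pm t)$, $k>0$, and a moving symbol is congruent to $(\nu^{c-1},t)$ or $(\nu^{b+1},t)$.
\end{itemize}
In each case the symbols remain distinct modulo $\FP$. So $\FP$ is unramified over $\frp$, and $S_\FP\otimes M$ is the direct sum of its weight lines. On each line, $M'$ differs from $M$ by a power $\FP^m$. We must show that $m$ is independent of the arrangement.

Consider a symbol that is not congruent to the pair $(a,u)$ of any degenerate left datum. The part of $S_\FP\otimes M$ beginning with this symbol is a direct summand of $S_\FP\otimes A$ or of $S_\FP\otimes B_\omega$ for a regular $\omega$. By induction it is isomorphic to the corresponding part for $M'$. By Lemma \ref{lem:lat}(1), $m$ is constant on the arrangements beginning with this symbol. The same holds on the right.

A symbol can be congruent to a degenerate datum only in case (c). It is then the partner, $(\nu^{1-c},-t)$ or $(\nu^{-1-b},-t)$. These two letters differ because $k\ge0$. So at most one symbol is excluded, and on one side only.

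Since we are not in the exceptional case, there are at least three blocks. Form the bipartite graph with a left and a right vertex for each block, joining the left vertex of each block to the right vertices of all the other blocks. Every edge is realized by the first and last blocks of an arrangement. With at least three blocks, this graph stays connected after one vertex is removed. Hence $m$ is constant.

As $S_0$ is factorial, we may rescale $M'$ so that $M'_\frp=M_\frp$ for all $\frp$ of height one.

\smallskip
\emph{Step 6: conclusion.} Fix $a$, and use primes for the objects attached to $M'$. Suppose first that $A\ne0$. Both $A$ and $A'$ span the part of the generic fiber beginning with a moving symbol. They are isomorphic, so Lemma \ref{lem:lat}(1) gives $A'=\gamma A$ with $\gamma$ in the fraction field of $S_a$.

Put $C=e_aM\cap K_0A$, so that $C/A$ is the sum of the degenerate $B_\omega$. At each prime of height one in $S_a$ we have $C=C'$ by Step 5, and $C/A$ and $C'/A'$ have the same finite length. So $\gamma$ is a unit, and $A'=A$. This equality is trivial if $A=0$.

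Let $E_\omega\subset e_aM$ be the preimage of $B_\omega$, so that $y_\omega E_\omega\subset A$.

Suppose that $\omega$ is regular. The images of $e_aM$ and $e_aM'$ modulo $K_0A$ are both isomorphic to $B_\omega$, hence proportional. They agree in codimension one, so they are equal. Take $m\in E_\omega$ and $m'\in E'_\omega$ with the same image. If $A=0$ then $m=m'$. Otherwise $y_\omega(m-m')\in A$. After localizing $S_a$ at the prime $(y_\omega)$, the element $m-m'$ lies in $C$ by Step 5, and there $C=A$. Since $A/y_\omega A$ is torsion-free over $S_a/y_\omega$, we get $m-m'\in A$. Thus $E'_\omega=E_\omega$.

Suppose that $\omega$ is degenerate. Then $E_\omega/A$ and $E'_\omega/A$ lie in $y_\omega^{-1}A/A$, which is torsion-free over $S_a/y_\omega$. They agree after localizing at $(y_\omega)$, and both are isomorphic to $B_\omega$. By Lemma \ref{lem:lat}(1),
\[
E'_\omega/A=\gamma_\omega\,(E_\omega/A)
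\]
for some $\gamma_\omega$ in the fraction field of $S_a/y_\omega$.

Now put $D=(M+M')/M$. The preceding statements and their versions on the right show that $D$ satisfies (i). Suppose that $D\ne0$. Then $\gamma_\omega\notin S_a/y_\omega$ for some degenerate $\omega$. This ring is normal, so $\gamma_\omega$ preserves no nonzero word space of $B_\omega$. Moreover $E'_\omega\cap e_aM\subset E_\omega$, because $y_\omega$ is injective on any other summand $B_{\omega'}$, where it acts by $\pm2t$. So $D$ satisfies (ii), contrary to Step 3. Hence $M'\subset M$, and by symmetry $M'=M$.
\end{proof}

\subsection{Extensions of irreducible representations}
\begin{proof}[Proof of Theorem \ref{thm:lin}]
Let $Y=Y(\FN(\beta;k,s))$. By Propositions \ref{prop:lin-p}, \ref{prop:lin-g} and \ref{prop:lin-u}, the completion of $Y$ is $\Phi_\beta(\CS_{p,q}(s))$, and $t$ is injective on $Y$. By Lemma \ref{lem:split}, $Y$ is split.

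The stack $[\CX/G_V]$ is the $\mathbb G_m$-torsor over $\FN(\beta;k,s)$ attached to $\Lambda$. Its Gysin sequence gives $Y([\CX/G_V])=Y/tY$, which is again split. Setting $T=1$ in $\CS_{p,q}(s)$, we conclude that
\[
\Phi_\beta(\ind_H^G\chi_s)\ \text{ is the completion of }\ Y([\CX/G_V]).
\]
Now apply \eqref{eq:Frob}, Theorem \ref{thm:Phi} and Proposition \ref{prop:wt}.
\end{proof}

\begin{rem}
Take $p=q=1$, $s=0$ and $\beta=\nu^{-1/2}+\nu^{1/2}$. Step 2 gives $e(w_+)M=(z,t)$. The class of $t$ spans a copy of the Steinberg representation inside $M/tM$, so $M/tM$ has torsion. Concretely, $\varphi\mapsto\varphi(0)-\varphi(\infty)$ on $C^\infty(\mathbb P^1(F))/\BC$ has relative matrix coefficients with compact support modulo $H$. Thus the Steinberg representation of $G_2$ is relatively supercuspidal, and should be added to the list in \cite[Theorem 1.4(2)]{Y23}.
\end{rem}

\subsection{Langlands parameters and Shalika models}
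\begin{proof}[Proof of Theorem \ref{thm:Lang}]
Let $k=0$. Then $\CX$ is a vector bundle, of some rank $r$ and with fiber coordinates $(\xi',v')$, over the variety of pairs consisting of a form and a vector $v$. The map $f$ is linear on the fibers. An element $y\in E_\beta^*$ annihilates the image of a fiber if and only if $y$ is skew-adjoint and $yv=0$. So the Fourier--Deligne transform of $f_!\Ql$ is $(g_s)_!\Ql[\dim E_\beta-2r](-r)$.

This transform is $t$-exact and raises weights by $\dim E_\beta$ \cite{Lau}. It takes $\IC(O_\frm)$ to the intersection complex of the orbit indexed by $\frn$, where $\mathrm Z(\frm)=\mathrm L(\frn)$ \cite{EM}. Hence $w_i(f,\frm)=w_i(g_s,\frn)$, which proves the first formula.

For the second we use a computation from the theta correspondence, see \cite{Gan}. Let $G\times G$ act on $\Omega=C_c^\infty(M_{2n}(F))$ by
\[
(h,h')\varphi(m)=\nu(h^{-1}h')^{u}\varphi(h^{-1}mh').
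\]
The submodule $\Omega_0=C_c^\infty(G)$ is the regular representation. So its $(\Sh,\psi^{-1})$-coinvariants under the second factor are $\ind_{\Sh}^G\psi$, up to the choice of $\psi$.

To compute the same coinvariants of $\Omega$, write $m=(m_1,m_2)$ with two blocks of $n$ columns, and take the Fourier transform in $m_2$. The twisted coinvariants under the unipotent radical of $\Sh$ are the test functions on
\[
\{(m_1,m_2^*)\in M_{2n\times n}(F)\times M_{n\times2n}(F):m_2^*m_1=\pm1\}.
\]
The group $G_n$ acts freely on this space with quotient $G/(G_n\times G_n)$. So the coinvariants of $\Omega$ are $\ind_{G_n\times G_n}^G\chi_s$, where $s\in\pm u+\frac12\BZ$.

Filter $\Omega/\Omega_0$ by rank. For the first factor, each piece is induced from a parabolic subgroup in which some Levi block acts by a character $\nu^j$ with $j\in\pm u+\frac12\BZ$. Choose $u$ so that no letter of $\beta$ has this form. Then $\Omega_0\to\Omega$ becomes an isomorphism after localizing the Bernstein center of the first factor at $\beta$. Localization commutes with coinvariants under the second factor, and does not change Ext groups into $\mathrm L(\frn)$. By \eqref{eq:Frob},
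\[
\Ext^i_{\Sh}(\mathrm L(\frn),\psi)\cong\Ext^i_{G_n\times G_n}(\mathrm L(\frn),\chi_s).
\]
For this $s$ we have $V_{s+1/2}=0$, so $g_s=g$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gen}]
A generic $\pi$ corresponds to the open orbit in $E_\beta^*$. So $w_i$ is computed on the stalk at a point $y$ of that orbit:
\[
w_i=\sum_j\dim\Gr^W_{j-i}H^j_c(g_s^{-1}(y)).
\]
Up to an affine space, the fiber of $g_s$ or of $g$ is the variety of symplectic forms on $\phi$. It is empty if $\phi$ is not symplectic. Otherwise, again up to an affine space, it is a product with the following factors:
\begin{itemize}
\item $\GL_{m_\delta}/\mathrm O_{m_\delta}$ for each symplectic $\delta$;
\item $\GL_{m_\delta}/\Sp_{m_\delta}$ for each orthogonal $\delta$;
\item $\GL_{m_\delta}$ for each pair $\delta\not\cong\delta^\vee$.
\end{itemize}
The cohomology of each factor is an exterior algebra on the transgressions of the Chern classes that vanish on the stabilizer. These are the odd Chern classes in the first two cases, and all of them in the third. There are $r$ generators in total, and each has weight one more than its degree. By Poincar\'e duality $w_i=\binom ri$.
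\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:inv}]
Here $s=0$ and $V_{1/2}=0$. So $v=0$, and $v'$ contributes only an affine space. After transposition, $g$ is defined like $f$, with skew-adjoint operators in place of self-adjoint ones. By hypothesis, no arrow with nonzero target is its own dual. Multiply one arrow of each dual pair by $-1$. This exchanges skew-adjoint and self-adjoint operators and preserves every orbit. Hence $w_i(g,\frm)=w_i(f,\frm)$.
\end{proof}

\end{document}
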